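\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}\newtheorem{example}[theorem]{Example}
\renewcommand{\P}{\mathbf P}
\newcommand{\E}{\mathbf E}
\newcommand{\R}{\mathbb R}
\newcommand{\BB}{\mathbb B}
\newcommand{\ve}{\mathsf e}
\newcommand{\vE}{\mathcal E}
\newcommand{\sT}{\mathcal T}
\newcommand{\dist}{\mathsf d}
\newcommand{\dint}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{Convex bodies homothetic to their Ulam floating bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that, in every dimension and at every level, a convex body homothetic to its Ulam floating body is an ellipsoid. The same holds for the transform generated by any spectral sublinear expectation other than the mean, and with homotheties replaced by affine maps. This follows from the convergence of the iterated transforms to ellipsoids, which is uniform over all convex bodies. As a special case, ellipsoids are the only convex bodies which are dilates of their centroid bodies; we extend this to $L^p$-centroid bodies with $1\le p\le2$.

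Keywords: centroid body; homothety conjecture; sublinear expectation; Ulam floating body; variance inequality

MSC 2020: Primary: 52A20, Secondary: 60D05, 52A22, 52A40
\end{abstract}

\section{Introduction}

Average quantiles, known in mathematical finance as expected shortfalls, are the pieces from which all law-determined sublinear expectations are assembled. They have a geometric counterpart. If $\xi$ is uniformly distributed on a convex body $K$, then the average quantiles of $\ip{\xi}{u}$ at level $\alpha$ form the support function of a convex body $\vE_\alpha(K)$, whose boundary consists of the barycentres of the caps of relative volume $\alpha$. This is the Ulam floating body of $K$, also called its body of buoyancy, see \cite{HSW}.

The representation theorem of Molchanov and Turin \cite[Th.~5.4, Cor.~6.5]{MT} expresses the transform of $K$ generated by any law-determined sublinear expectation as the closed convex hull of integrals
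\[
 \vE_\nu(K)=\int_{(0,1]}\vE_\alpha(K)\,\nu(\mathrm d\alpha)
\]
with respect to probability measures $\nu$. It does not say how the shape of these integrals is related to that of $K$. In particular, it is left open in \cite[Sec.~6.4]{MT} whether only ellipsoids are homothetic to their transforms, even for a single Ulam floating body. The latter problem is also Question~2 in \cite{Zaw}.

In this paper we settle the question for all the integrals that appear in the representation. For every $\nu\ne\delta_1$, the iterates $\vE_\nu^n(K)$ approach ellipsoids in the Banach--Mazur distance, uniformly in $K$ (Theorem~\ref{th:uniform}). Hence $\vE_\nu(K)$ is an affine image of $K$ only if $K$ is an ellipsoid (Theorem~\ref{th:main}). No smoothness, symmetry or closeness to a ball is assumed.

The closest earlier results are planar or local. The centroid body $\Gamma K$ of an origin symmetric $K$ equals $\vE_{1/2}(K)$. Petty \cite[Th.~5.6]{Petty} proved that a planar body which is a dilate of its centroid body is an ellipse. In higher dimensions this is Problem~1 of Reuter \cite{Reuter}, who solved it, and its $L^p$-variant, near the ball. A local result for Ulam floating bodies, due to V.~Shaw, is reported in \cite{Zaw}. For convex floating bodies the question goes back to Sch\"utt and Werner \cite{SW}, see also \cite{WY}. There it has a negative answer: Alfonseca, Nazarov, Ryabogin, Stancu and Yaskin found planar counterexamples, see the account in \cite{Zaw}. Several other fixed point problems have been solved by continuous Steiner symmetrisation \cite{DW,LX,MSY}. That method treats the fixed points as critical points of a functional, and we know of no such functional here. Our convergence result may be viewed as a discrete analogue of Andrews' theorem on the affine normal flow \cite{And}.

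Section~\ref{sec:prelim} introduces profiles of a convex body, which are concave defining functions with two-sided bounds on the Hessian, and gives the variants of the Cram\'er--Rao and Brascamp--Lieb inequalities that we need. Section~\ref{sec:lift} contains the key construction. A profile is used to add one coordinate to $\xi$, and the transform of the extended vector yields a profile of $\vE_\nu(K)$ with the same bounds. Section~\ref{sec:iter} shows that the gap between the bounds contracts under iteration and derives the main results. Section~\ref{sec:centroid} deals with $L^p$-centroid bodies and lists the questions that remain open.

\section{Spectral transforms and profiles}\label{sec:prelim}

\subsection{Definition and examples}

Let $d\ge2$. We write $\BB$ for the Euclidean unit ball, $V_d$ for the volume and $h(K,\cdot)$ for the support function. A convex body is a compact convex set with nonempty interior; for standard facts see \cite{Sch}. Symmetric matrices are ordered as quadratic forms.

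The \emph{average quantile} of a bounded random variable $\beta$ with quantile function $q_s(\beta)$ is
\[
 \ve_\alpha(\beta)=\frac1\alpha\int_0^\alpha q_{1-s}(\beta)\dint s,\qquad \alpha\in(0,1].
\]
If $\P\{\beta>t\}=\alpha$, then
\begin{equation}\label{eq:avq}
 \ve_\alpha(\beta)=t+\alpha^{-1}\E(\beta-t)_+ .
\end{equation}
A probability measure $\nu$ on $(0,1]$ defines the \emph{spectral sublinear expectation} $\ve_\nu=\int\ve_\alpha\,\nu(\mathrm d\alpha)$. For a bounded random vector $\xi$, let $\vE_\nu(\xi)$ be the compact convex set with support function $u\mapsto\ve_\nu(\ip\xi u)$. We write $\vE_\nu(K)$ if $\xi$ is uniform on $K$, and $\vE_\alpha$ if $\nu=\delta_\alpha$.

The \emph{spectral transform} $K\mapsto\vE_\nu(K)$ commutes with invertible affine maps and satisfies $\vE_\nu(K)\subseteq K$. It is continuous in the Hausdorff metric, by bounded convergence of quantiles. Since $\vE_1(K)$ is a singleton, we assume throughout that $\nu\neq\delta_1$, and fix $a\in(0,1/2)$ with $\nu([a,1-a])>0$.

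\begin{example}\label{ex:basic}
The Ulam floating body $\mathrm M_\delta(K)$, $0<\delta<V_d(K)$, equals $\vE_\alpha(K)$ with $\alpha=\delta/V_d(K)$. The expectation of the convex hull of $m\ge2$ independent uniform points in $K$ equals $\vE_\nu(K)$ with $\nu(\mathrm d\alpha)=m(m-1)\alpha(1-\alpha)^{m-2}\dint\alpha$, see \cite[Sec.~6.2]{MT}. In both cases $\int\alpha^{-1}\nu(\mathrm d\alpha)<\infty$.
\end{example}

Let $\dist(K)$ be the smallest $\lambda$ such that $E\subseteq K-x\subseteq\lambda E$ for a point $x$ and a centred ellipsoid $E$. This Banach--Mazur distance to the ball is continuous and affine invariant, and equals one exactly for ellipsoids.

\subsection{Profiles}

\begin{definition}
Let $A\le B$ be positive definite matrices. A continuous function $U$ on a convex body $K$ is \emph{pinched between $A$ and $B$} if $U(x)+\ip{Ax}x$ is concave and $U(x)+\ip{Bx}x$ is convex. A \emph{profile} of $K$ is a pinched function that vanishes on $\partial K$. The body $K$ is \emph{$\Lambda$-pinched} if it has a profile pinched between $A$ and $\Lambda A$ for some $A$.
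\end{definition}

Being $\Lambda$-pinched is an affine invariant property. A pinched function has a Lipschitz gradient, and
\[
 H_U=-\tfrac12\nabla^2U
\]
exists and lies between $A$ and $B$ almost everywhere. A profile is positive in the interior of $K$, where we define its \emph{slope} $S_U=-\nabla\sqrt U$. Let $U$ attain its maximum $r_U^2$ at $x_U$, and put $E_A=\{x:\ip{Ax}x\le1\}$. Expanding $U$ at $x_U$ gives
\begin{equation}\label{eq:sandwich}
 E_B\subseteq r_U^{-1}(K-x_U)\subseteq E_A .
\end{equation}

\begin{lemma}\label{lem:profile}
If $h(K,\cdot)-c|\cdot|$ and $C|\cdot|-h(K,\cdot)$ are convex for some $c,C>0$, then $K$ is $\Lambda$-pinched with $\Lambda$ depending only on $c$ and $C$. If $K$ is origin symmetric, the profile can be chosen even.
\end{lemma}
\begin{proof}
After a translation, which is not needed in the symmetric case, $c\BB\subseteq K\subseteq2C\BB$. Put $h=h(K,\cdot)$. For almost all unit $u$, the Hessian form of $h^2/2$ at $u$ takes the value
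\[
 h\ip{\nabla^2h\,e}e+(sh+\ip{\nabla h}e)^2
\]
on $e+su$, where $e\perp u$. This lies between two positive multiples of $|e|^2+s^2$ that depend only on $c$ and $C$. The Legendre transform $\|x\|_K^2/2$ of $h^2/2$ satisfies the reciprocal bounds, so $1-\|x\|_K^2$ is the required profile.
\end{proof}

\subsection{Two variance inequalities}

We use the convention $s_+^{-\gamma}=0$ for $s\le0$. Let $\Phi$ be continuous and concave on a convex body $K\subseteq\R^k$, with maximum $m>0$, and let $D=\{\Phi>0\}$. Contracting $D$ by the factor $1-s$ towards a maximum point shows that
\begin{equation}\label{eq:layer}
 V_k(\{0<\Phi<sm\})\le ks\,V_k(D),\qquad s\in(0,1).
\end{equation}
Hence
\begin{equation}\label{eq:ui}
 \int\Phi_+^{-\gamma}\dint x\le C(k,\gamma)V_k(D)\,m^{-\gamma},\qquad \gamma\in(0,1).
\end{equation}
By uniform integrability, $\Phi_+^{-1/2}\in L^1(K)$ depends continuously on such $\Phi$ in the uniform norm.

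Let $\mu_\Phi$ be the probability measure with density proportional to $\Phi_+^{1/2}$, and define the matrix $\Sigma(\Phi)$ by
\[
 \ip{\Sigma(\Phi)e}e=\Big(\int\Phi_+^{1/2}\dint x\Big)^{-1}\min_{b\in\R}\int(\ip xe-b)^2\,\Phi_+^{-1/2}\dint x .
\]
The first part of the next lemma is a Cram\'er--Rao inequality. The second is a variant of the Brascamp--Lieb inequality \cite{BL}; see \cite{Ng} for related inequalities for powers of concave functions. Its derivation from Pr\'ekopa's theorem follows the idea of \cite{BoLe}.

\begin{lemma}\label{lem:var}
Let $\Phi$ be pinched on $K$, with $\Phi\le0$ on $\partial K$ and $\max\Phi>0$.
\begin{enumerate}[i)]
\item $\Sigma(\Phi)\ge\big(\int H_\Phi\dint\mu_\Phi\big)^{-1}$.
\item Let $L$ be a closed convex set with $\mu_\Phi(L)>0$, and let $\bar x$ be the barycentre of $\mu_\Phi$ restricted to $L$. Then, for all $e$,
\[
 \int_L\ip{x-\bar x}e^2\,\Phi_+^{-1/2}\dint x\le\int_L\ip{H_\Phi^{-1}e}e\,\Phi_+^{1/2}\dint x .
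\]
In particular, $\Sigma(\Phi)\le\int H_\Phi^{-1}\dint\mu_\Phi$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) The function $f=\Phi_+^{1/2}$, extended by zero, belongs to $W^{1,1}(\R^k)$ by \eqref{eq:ui}, and $\partial_wf=\frac12\Phi_+^{-1/2}\partial_w\Phi$. Since $\partial_w\Phi$ is Lipschitz, integration by parts yields
\[
 \ip ew\int f=-\int(\ip xe-b)\,\partial_wf,\qquad
 \frac14\int(\partial_w\Phi)^2\Phi_+^{-1/2}=\frac12\int\partial_w\Phi\,\partial_wf=\int\ip{H_\Phi w}w f .
\]
By the Cauchy--Schwarz inequality, $\ip ew^2\le\ip{\Sigma(\Phi)e}e\int\ip{H_\Phi w}w\dint\mu_\Phi$. Take $w=(\int H_\Phi\dint\mu_\Phi)^{-1}e$.

(ii) Assume first that $\Phi$ is smooth near $K$. For $\eps>0$, put $\varphi=\ip{H_\Phi^{-1}e}e+\eps$ and
\[
 \Psi(x,s)=\Phi(x)+2s\ip{x-\bar x}e-s^2\varphi(x).
\]
The Hessian of $\Psi$ is negative definite at $s=0$, so $\Psi$ is concave on $K\times(-s_0,s_0)$ for some $s_0>0$. Marginals of log-concave functions are log-concave \cite{Pre}, so
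\[
 J(s)=\int_{K\cap L}\Psi(x,s)_+^{3/2}\dint x
\]
is log-concave. It is twice continuously differentiable near zero by the continuity noted after \eqref{eq:ui}. The choice of $\bar x$ gives $J'(0)=0$, and so
\[
 0\ge J''(0)=3\int_L\ip{x-\bar x}e^2\Phi_+^{-1/2}-3\int_L\varphi\,\Phi_+^{1/2}.
\]
Let $\eps\downarrow0$.

In general, apply this to mollifications of $\Phi-\delta$ on the body $\{\Phi\ge\delta/2\}$, which lies in the interior of $K$. Their Hessians obey the same bounds and converge almost everywhere. Remove the mollification and then let $\delta\downarrow0$, using Fatou's lemma on the left and dominated convergence on the right.
\end{proof}

\section{Transform of profiles}\label{sec:lift}

\subsection{Adding a coordinate}

Let $U$ be a profile of $K$ and $V=V_d(K)$. Take independent $\xi$ and $\theta$, uniformly distributed on $K$ and $[0,\pi]$, and put
\[
 \zeta=\sqrt{U(\xi)}\cos\theta .
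\]
The vector $(\xi,\zeta)\in\R^{d+1}$ has density $(\pi V)^{-1}(U(x)-y^2)_+^{-1/2}$. If $K=\BB$ and $U=1-|x|^2$, this density is rotation invariant, which motivates the choice of $\zeta$.

The set $\vE_\nu((\xi,\zeta))$ is symmetric in the last coordinate and projects onto $Z=\vE_\nu(K)$. It therefore has the form
\[
 \{(z,y):\ z\in Z,\ |y|\le g(z)\}
\]
with a concave upper semicontinuous $g$. Define $\sT U=g^2$. The map $\sT$ commutes with affine changes of the variable and with multiplication by positive constants.

For $v\in\R^d$ and $t\in\R$, put
\[
 \Phi^{v,t}(x)=U(x)-(t-\ip xv)^2 .
\]
This function is nonpositive on $\partial K$, and $H_{\Phi^{v,t}}=H_U+vv^\top$. For $\alpha\in(0,1)$, let $t(\alpha,v)$ be the solution of $\P\{\ip\xi v+\zeta>t\}=\alpha$, and write $\Phi_{\alpha,v}=\Phi^{v,t(\alpha,v)}$. Let $\mu_v$ be the probability measure on $K$ with density proportional to
\[
 \int_{(0,1)}\alpha^{-1}(\Phi_{\alpha,v})_+^{1/2}\,\nu(\mathrm d\alpha).
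\]
The proof below shows that this function is integrable.

\begin{theorem}\label{th:step}
Let $U$ be a profile of $K$ pinched between $A$ and $B$, where $B\le\Lambda A$. Then $U'=\sT U$ is a profile of $Z=\vE_\nu(K)$ pinched between the same matrices. It is twice continuously differentiable in the interior of $Z$, and for each interior point $z$, with $v=S_{U'}(z)$,
\begin{equation}\label{eq:step}
 B-H_{U'}(z)\ge\int(B-H_U)\dint\mu_v,\qquad
 H_{U'}(z)-A\ge\frac1\Lambda\int(H_U-A)\dint\mu_v .
\end{equation}
\end{theorem}
\begin{proof}
\textsl{A single level.} Let $G(v,t)=\E(\ip\xi v+\zeta-t)_+$. Conditioning on $\xi$ shows that the distributional Hessian of $G$ is
\[
 \frac1{\pi V}\int_K\binom x{-1}\binom x{-1}^{\!\top}(\Phi^{v,t})_+^{-1/2}\dint x .
\]
On the open set of $(v,t)$ with $\max\Phi^{v,t}>0$, it is continuous and $\partial_t^2G>0$. This set contains $(v,t(\alpha,v))$, since a hyperplane with positive mass on both sides meets the open convex set $\{y^2<U(x)\}$. As $t(\alpha,v)$ solves $\partial_tG=-\alpha$, it is continuously differentiable in $v$.

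Put $F_\alpha(v)=\ve_\alpha(\ip\xi v+\zeta)$, and let $\Omega$ be the event $\{\ip\xi v+\zeta>t(\alpha,v)\}$. By \eqref{eq:avq}, $\nabla F_\alpha=\E(\xi\,|\,\Omega)$. Integrating over $\theta$,
\[
 \gamma_\alpha(v):=F_\alpha(v)-\ip v{\nabla F_\alpha(v)}=\E(\zeta\,|\,\Omega)
 =\frac1{\pi\alpha V}\int(\Phi_{\alpha,v})_+^{1/2}\dint x\in(0,r_U].
\]
Furthermore, $\alpha\nabla^2F_\alpha$ is the Schur complement of $\partial_t^2G$ in the Hessian of $G$. This means that
\begin{equation}\label{eq:hess}
 \nabla^2F_\alpha(v)=\gamma_\alpha(v)\,\Sigma(\Phi_{\alpha,v}).
\end{equation}

\textsl{Integration over the levels.} By Lemma~\ref{lem:var}(ii), $\nabla^2F_\alpha\le r_UA^{-1}$, while $F_1$ is linear. Hence $F=\int F_\alpha\,\nu(\mathrm d\alpha)$ is twice continuously differentiable, and
\[
 \gamma(v):=F(v)-\ip v{\nabla F(v)}=\int_{(0,1)}\gamma_\alpha(v)\,\nu(\mathrm d\alpha)\in(0,r_U].
\]
The matrix $\nabla^2F/\gamma$ and the measure $\mu_v$ are the averages of $\Sigma(\Phi_{\alpha,v})$ and $\mu_{\Phi_{\alpha,v}}$ with respect to the same probability measure $\gamma_\alpha\nu(\mathrm d\alpha)/\gamma$. Lemma~\ref{lem:var} and the convexity of matrix inversion give
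\[
 \Big(\int(H_U+vv^\top)\dint\mu_v\Big)^{-1}\le\frac{\nabla^2F(v)}{\gamma(v)}\le\int(H_U+vv^\top)^{-1}\dint\mu_v .
\]
Put $A_v=A+vv^\top$. If $0\le\psi\le(\Lambda-1)A_v$, then
\begin{equation}\label{eq:resolvent}
 (A_v+\psi)^{-1}\le A_v^{-1}-\Lambda^{-1}A_v^{-1}\psi A_v^{-1}\le(A_v+\psi/\Lambda)^{-1}.
\end{equation}
Indeed, conjugation by $A_v^{1/2}$ reduces this to $(1+s)^{-1}\le1-s/\Lambda\le(1+s/\Lambda)^{-1}$ for $0\le s\le\Lambda-1$. Apply the first inequality to $\psi=H_U-A$, integrate, and apply the second to $\bar\psi=\int(H_U-A)\dint\mu_v$. We obtain
\begin{equation}\label{eq:twosided}
 (A_v+\bar\psi)^{-1}\le\frac{\nabla^2F(v)}{\gamma(v)}\le(A_v+\bar\psi/\Lambda)^{-1}.
\end{equation}

\textsl{Legendre transform.} By the definition of $g$, we have $F(v)=\max_{z\in Z}(\ip zv+g(z))$. Since $\nabla^2F$ is positive definite, $\nabla F$ is a diffeomorphism from $\R^d$ onto an open subset of $Z$. This subset contains every point at which $g$ has a supergradient, so it is the interior of $Z$. At $z=\nabla F(v)$,
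\[
 g(z)=\gamma(v),\qquad\nabla g(z)=-v,\qquad\nabla^2g(z)=-(\nabla^2F(v))^{-1}.
\]
Thus $S_{U'}(z)=v$ and
\[
 H_{U'}(z)+vv^\top=\gamma(v)(\nabla^2F(v))^{-1}.
\]
Now \eqref{eq:twosided} reads $A+\bar\psi/\Lambda\le H_{U'}(z)\le A+\bar\psi$, which is \eqref{eq:step}.

In particular, $A\le H_{U'}\le B$, so $|\nabla U'(z)|=2g(z)|v|$ is bounded. If $z$ tends to $\partial Z$, then $|v|\to\infty$, and so $g(z)\to0$. The boundary values of $g$ are its limits along segments from the interior. Hence $U'$ is continuous and vanishes on $\partial Z$.
\end{proof}

Thus, if $K$ is $\Lambda$-pinched, so is every integral with $\nu\ne\delta_1$ in the representation \cite[Cor.~6.5]{MT} of any sublinear transform of $K$.

\subsection{A minorisation condition}

Inequalities \eqref{eq:step} may be read as one step of a Markov chain, which moves from a point of slope $v$ to a point with distribution $\mu_v$. The next result shows that the chain is drawn towards slope zero. It will provide a Doeblin condition.

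\begin{lemma}\label{lem:doeblin}
There are $\eps,r,\rho\in(0,1)$ and $R>0$, depending only on $d$, $\nu$ and $\Lambda$, such that the following holds for every profile $U$ pinched between $I$ and $\Lambda I$.
\begin{enumerate}[i)]
\item For all $v$,
\[
 \mu_v\big\{x:\ |S_U(x)|\le\min(R,\ \rho|v|+(1-\rho)r/2)\big\}\ge\eps .
\]
\item If $|v|\le r$, then $\mu_v\ge\eps\sigma_U$, where $\sigma_U$ is the uniform distribution on $x_U+rr_U\BB$.
\end{enumerate}
\end{lemma}
\begin{proof}
Translations and the rescaling $U\mapsto s^2U(\cdot/s)$ preserve Hessians and slopes. So assume $x_U=0$ and $r_U=1$; then $K\subseteq\BB$. Below, $c$ denotes positive constants depending only on $d,\nu,\Lambda$.

The gradient of $U'=\sT U$ is $2\Lambda$-Lipschitz and vanishes at a point of $Z\subseteq\BB$. Hence $2\gamma(v)|v|\le4\Lambda$, and so $\gamma(v)(1+|v|)\le3\Lambda$. The density of $\mu_v$ is therefore at least
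\begin{equation}\label{eq:density}
 c(1+|v|)\int_{[a,1-a]}(\Phi_{\alpha,v})_+^{1/2}\,\nu(\mathrm d\alpha).
\end{equation}

Choose $\eta>0$ with $(d+1)\eta^{1/4}<a$. Since $U(\xi)-\zeta^2=U(\xi)\sin^2\theta$, \eqref{eq:layer} gives
\[
 \P\{U(\xi)-\zeta^2<\eta\}\le d\eta^{1/2}+\eta^{1/4}<a .
\]
Let $\alpha\in[a,1-a]$ and $t=t(\alpha,v)$. The convex set $\{U(x)-y^2\ge\eta\}$ has probability greater than $1-a$, so it meets the hyperplane $\ip xv+y=t$. Thus $\Phi=\Phi_{\alpha,v}$ attains a maximum of at least $\eta$ at an interior point $x_1$.

Put $\ell=t-\ip{x_1}v$. The equation $\nabla\Phi(x_1)=0$ says that $S_U(x_1)=\ell v/\sqrt{U(x_1)}$. Since $\ell^2/U(x_1)=1-\Phi(x_1)/U(x_1)\le1-\eta$,
\begin{equation}\label{eq:drift}
 |S_U(x_1)|\le\rho|v|,\qquad\text{where }\rho=\sqrt{1-\eta}.
\end{equation}
For $0<s\le\sqrt{\eta/2}$, consider the ellipsoid
\[
 W_s=\{x:\ \Lambda|x-x_1|^2+\ip{x-x_1}v^2\le s^2\}.
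\]
Expanding $\Phi$ at $x_1$ shows that $W_s\subseteq K$ and $U\ge\Phi\ge\eta/2$ on $W_s$. Also $V_d(W_s)\ge cs^d/(1+|v|)$.

Fix $r>0$ with $4r^2(\Lambda+r^2)\le\eta/2$. Choose $R=R(\eta,\Lambda)$ so that $S_U$ is bounded by $R$ and is $R$-Lipschitz on the convex set $\{U\ge\eta/2\}$. Take
\[
 s=\min\big(\sqrt{\eta/2},\ (1-\rho)r/(2R)\big).
\]
By \eqref{eq:drift}, $W_s$ lies in the set from (i), for each $\alpha\in[a,1-a]$. Integrating \eqref{eq:density} over this set proves (i).

Since $H_U\ge I$ and $U\le1$, we have $|x_1|\le|\nabla U(x_1)|/2\le|S_U(x_1)|\le|v|$. If $|v|\le r$, the choice of $r$ gives $r\BB\subseteq W_{\sqrt{\eta/2}}$. Then \eqref{eq:density} is at least $c$ on $r\BB$, which proves (ii).
\end{proof}

\section{Iterated transforms}\label{sec:iter}

\subsection{Pinched bodies}

\begin{theorem}\label{th:exp}
For each $\Lambda\ge1$ there are $C>0$ and $\tau\in(0,1)$, depending only on $d$, $\nu$ and $\Lambda$, with the following property. For every $\Lambda$-pinched body $K$ there exist a centred ellipsoid $E$, points $x_n$ and numbers $r_n>0$ such that
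\[
 E\subseteq r_n^{-1}\big(\vE_\nu^n(K)-x_n\big)\subseteq(1+C\tau^n)E,\qquad n\ge0 ,
\]
where $\vE_\nu^n$ denotes the $n$-th iterate of $\vE_\nu$.
\end{theorem}
\begin{proof}
Let $U_0$ be a profile of $K$ pinched between $A$ and $B\le\Lambda A$, and let $U_n=\sT^nU_0$. By Theorem~\ref{th:step}, $U_n$ is a profile of $\vE_\nu^n(K)$ with the same bounds. After a linear change of the variable, $A=I$. With the constants of Lemma~\ref{lem:doeblin}, choose $k$ with $\rho^kR\le r/2$, and put $n_0=k+2$.

Start from any interior point $X_{n_0}$ of $\vE_\nu^{n_0}(K)$ and define $X_{n_0-1},\dots,X_0$ successively. Given $X_{j+1}$, put $v_{j+1}=S_{U_{j+1}}(X_{j+1})$, and let $X_j$ have the distribution $\mu_{v_{j+1}}$ associated with $U_j$. By Lemma~\ref{lem:doeblin}(i), with probability at least $\eps^{k+1}$,
\[
 |v_{n_0-1-i}|\le\rho^iR+r/2,\qquad i=0,\dots,k,
\]
and then $|v_1|\le r$. By part (ii), the distribution of $X_0$ dominates $\eps^{n_0}\sigma_{U_0}$.

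Put $\bar H=\int H_{U_0}\dint\sigma_{U_0}$ and $\kappa=(\eps/\Lambda)^{n_0}$. The integrands in \eqref{eq:step} are positive semidefinite, so iterating these inequalities gives
\[
 B-H_{U_{n_0}}\ge\kappa(B-\bar H),\qquad H_{U_{n_0}}-A\ge\kappa(\bar H-A).
\]
The matrix $\bar H$ does not depend on the starting point. Hence $U_{n_0}$ is pinched between $A_1=A+\kappa(\bar H-A)$ and $B_1=B-\kappa(B-\bar H)$, where
\[
 A\le A_1\le B_1\le B,\qquad B_1-A_1=(1-\kappa)(B-A).
\]
These relations are invariant under linear changes of the variable, and $B_1\le\Lambda A_1$. So the argument can be repeated with the same $\kappa$ and $n_0$.

We obtain matrices $A_j$ increasing and $B_j$ decreasing to a common limit $A_\infty$, with
\[
 B_j\le\lambda_j^2A_j,\qquad\lambda_j^2=1+(\Lambda-1)(1-\kappa)^j,
\]
such that $U_n$ is pinched between $A_j$ and $B_j$ for $n\ge jn_0$. By \eqref{eq:sandwich}, a homothetic copy of $\vE_\nu^n(K)$ then lies between $\lambda_j^{-1}E_{A_\infty}$ and $\lambda_jE_{A_\infty}$. Take $j=\lfloor n/n_0\rfloor$.
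\end{proof}

\subsection{General convex bodies}

Call $K$ \emph{normalised} if $\BB\subseteq K\subseteq d\BB$. By John's theorem, every convex body has a normalised affine image. Write $h_\alpha=h(\vE_\alpha(K),\cdot)$ and $h_\nu=h(\vE_\nu(K),\cdot)$.

For $\alpha\in(0,1)$, the function $h_\alpha$ is twice continuously differentiable away from the origin. For unit $u$,
\begin{equation}\label{eq:dupin}
 \ip{\nabla^2h_\alpha(u)e}e=\frac1{\alpha V_d(K)}\min_{b\in\R}\int_{K\cap\Pi}(\ip xe-b)^2\dint x ,
\end{equation}
where $\Pi$ is the hyperplane with normal $u$ that cuts off the volume $\alpha V_d(K)$ in the direction $u$. This is Dupin's classical formula, see \cite{Zaw}. It follows from \eqref{eq:avq} in the same way as \eqref{eq:hess}.

\begin{lemma}\label{lem:bounds}
Let $K$ be normalised. Then $\nabla^2h_\alpha(u)\le C(d)\alpha^{-1}I$ for unit $u$, and $h_\nu-c|\cdot|$ is convex for some $c=c(d,\nu)>0$. If $\int\alpha^{-1}\nu(\mathrm d\alpha)<\infty$, then $\vE_\nu(K)$ is $\Lambda$-pinched with $\Lambda=\Lambda(d,\nu)$.
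\end{lemma}
\begin{proof}
The upper bound is immediate from \eqref{eq:dupin}. Choose $s>0$ with $1-(1-s)^d<a$. For $\alpha\in[a,1-a]$, the hyperplane $\Pi$ meets $(1-s)K$, so $K\cap\Pi$ contains a $(d-1)$-dimensional ball of radius $s$. This bounds $\nabla^2h_\alpha(u)$ from below on $u^\perp$. Integrating over $\alpha$ proves the second claim. The last one follows from Lemma~\ref{lem:profile}.
\end{proof}

If $\int\alpha^{-1}\nu(\mathrm d\alpha)=\infty$, pinching has to be gained gradually. Let $w_K=h(K-K,\cdot)$. For a matrix $N$, let $\|N\|_K$ be its operator norm for the unit ball $K-K$, and let
\[
 \Delta_Nh(u)=\tfrac12\big(h(u+N^\top u)+h(u-N^\top u)\big)-h(u).
\]
For $Q>0$, let $\omega_Q(K)$ be the smallest $\omega\ge0$ such that
\[
 \Delta_Nh(K,\cdot)\le(\omega+Q\|N\|_K^2)\,w_K\qquad\text{whenever }N^2=0 .
\]
This quantity is affine invariant. Since $\Delta_Nh(K,\cdot)\le\frac12\|N\|_Kw_K$, we have $\omega_Q\le1/(16Q)$.

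\begin{lemma}\label{lem:modulus}
There is $Q=Q(d,\nu)$ such that $\omega_Q(\vE_\nu(K))\le\frac12\omega_Q(K)$ for all convex bodies $K$.
\end{lemma}
\begin{proof}
Let $K$ be normalised and $Z=\vE_\nu(K)$. By Lemma~\ref{lem:bounds}, $w_K$ and $w_Z$ are comparable to $|\cdot|$, with constants depending only on $d$ and $\nu$. Hence $\|N\|_K$ and $\|N\|_Z$ are comparable to the Euclidean operator norm $\|N\|$.

Fix $N$ with $N^2=0$, and put $\eps=2d(\omega_Q(K)+Q\|N\|_K^2)$ and $\lambda=(1+\eps)^{-d}$. The bodies $K_\pm=(I\pm N)K$ have the same volume as $K$, and
\[
 \tfrac12(K_++K_-)\subseteq K+\eps\BB\subseteq(1+\eps)K .
\]
Apply the Brunn--Minkowski inequality to the caps of $K_\pm$ of relative volume $s$ in the direction $u$. With $\xi$ uniform on $K$, this gives
\[
 \tfrac12\big(q_{1-s}(\ip\xi{u+N^\top u})+q_{1-s}(\ip\xi{u-N^\top u})\big)\le(1+\eps)\,q_{1-\lambda s}(\ip\xi u).
\]
Averaging over $s\in(0,\alpha)$ yields $\Delta_Nh_\alpha\le(1+\eps)h_{\lambda\alpha}-h_\alpha$. All the quantiles of $\ip\xi u$ lie in $[-d|u|,d|u|]$, so $h_{\lambda\alpha}(u)-h_\alpha(u)\le2d(1-\lambda)|u|$. Therefore,
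\[
 \Delta_Nh_\alpha(u)\le3d^2\eps|u|,\qquad\alpha\in(0,1].
\]
We also have $\Delta_Nh_\alpha(u)\le C(d)\alpha^{-1}\|N\|^2|u|$. For $\|N\|\le1/2$ this follows from Lemma~\ref{lem:bounds} and Taylor's formula. Otherwise it holds because $h_\alpha$ is $d$-Lipschitz.

Use the first bound for $\alpha<b$ and the second for $\alpha\ge b$. With $C=C(d,\nu)$,
\[
 \Delta_Nh_\nu\le C\Big(\nu((0,b))\big(\omega_Q(K)+Q\|N\|_Z^2\big)+b^{-1}\|N\|_Z^2\Big)w_Z .
\]
Choose $b>0$ with $C\nu((0,b))\le1/2$, and take $Q=2C/b$.
\end{proof}

\begin{theorem}\label{th:uniform}
For every probability measure $\nu\neq\delta_1$ on $(0,1]$,
\[
 \lim_{n\to\infty}\ \sup_K\ \dist\big(\vE_\nu^n(K)\big)=1,
\]
where $K$ runs through all convex bodies in $\R^d$. If $\int\alpha^{-1}\nu(\mathrm d\alpha)<\infty$, then the conclusion of Theorem~\ref{th:exp} holds for every convex body $K$ and $n\ge1$, with $C$ and $\tau$ depending only on $d$ and $\nu$.
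\end{theorem}
\begin{proof}
The second statement follows from Lemma~\ref{lem:bounds} and Theorem~\ref{th:exp}.

Suppose that the first fails, so that $\dist(\vE_\nu^{n_j}(K_j))\ge1+\delta$ for some $\delta>0$, bodies $K_j$ and $n_j\to\infty$. Fix $m$. Replacing $K_j$ by an affine image, assume that $\vE_\nu^{n_j-m-1}(K_j)$ is normalised, and put $L_j=\vE_\nu^{n_j-m}(K_j)$. Then $L_j\subseteq d\BB$ and $h(L_j,\cdot)-c|\cdot|$ is convex. By Lemma~\ref{lem:modulus}, $\omega_Q(L_j)\to0$.

A subsequence of $L_j$ converges to a convex body $L$. Its support function $h$ is such that $h-c|\cdot|$ is convex and
\[
 \Delta_Nh(u)\le C_0\|N\|^2|u|\qquad\text{whenever }N^2=0,
\]
where $C_0=C_0(d,\nu)$. For unit $u$ and $e\perp u$, the choice $N=ue^\top$ gives
\[
 h(u+e)+h(u-e)-2h(u)\le2C_0|e|^2 .
\]
So the restriction $f$ of $h$ to any great circle satisfies $f''+f\le2C_0$ as a distribution. This means that $2C_0|\cdot|-h$ is convex.

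By Lemma~\ref{lem:profile}, $L$ is $\Lambda$-pinched with $\Lambda$ independent of $m$. Theorem~\ref{th:exp} and continuity now yield
\[
 1+\delta\le\lim_j\dist(\vE_\nu^m(L_j))=\dist(\vE_\nu^m(L))\le1+C\tau^m ,
\]
which is false for large $m$.
\end{proof}

\subsection{The homothety problem}

\begin{theorem}\label{th:main}
Let $\nu\ne\delta_1$ be a probability measure on $(0,1]$, and let $K$ be a convex body in $\R^d$. The following statements are equivalent:
\begin{enumerate}[i)]
\item $K$ is an ellipsoid;
\item $\vE_\nu(K)$ is homothetic to $K$;
\item $\vE_\nu^n(K)$ is an affine image of $K$ for some $n\ge1$.
\end{enumerate}
\end{theorem}
\begin{proof}
Affine equivariance shows that (i) implies (ii), and (ii) trivially implies (iii). If (iii) holds, then $\vE_\nu^{nj}(K)$ is an affine image of $K$ for all $j$. Hence $\dist(K)=\dist(\vE_\nu^{nj}(K))$, and the right-hand side tends to one by Theorem~\ref{th:uniform}.
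\end{proof}

Example~\ref{ex:basic} gives the following special cases.

\begin{corollary}
A convex body $K$ is an ellipsoid if it is homothetic to $\mathrm M_\delta(K)$ for one $\delta\in(0,V_d(K))$, or to the expected convex hull of $m$ independent uniform points in $K$ for one $m\ge2$.
\end{corollary}

\section{Centroid bodies and general sublinear transforms}\label{sec:centroid}

\subsection{$L^p$-centroid bodies}

Up to a constant factor, the \emph{$L^p$-centroid body} \cite{LZ} is defined by $h(\Gamma_pK,u)=\|\ip\xi u\|_p$, where $\xi$ is uniform on $K$. For origin symmetric $K$ it is generated by a one-sided moment, see \cite[Sec.~6.3]{MT}. This sublinear expectation is not spectral, but the same construction applies if $p\le2$.

\begin{theorem}
Let $p\in[1,2]$. For every convex body $K$, suitable dilates of $\Gamma_p^nK$ converge to an ellipsoid. Consequently, if $\Gamma_pK$ is a dilate of $K$, or any linear image of $K$, then $K$ is an ellipsoid.
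\end{theorem}
\begin{proof}
Since $\Gamma_p$ commutes with linear maps, it suffices to prove convergence. We may assume that $K$ is origin symmetric, because $\Gamma_pK$ is. Then $\Gamma_1K=\vE_{1/2}(K)$ and Theorem~\ref{th:uniform} applies, while $\Gamma_2K$ is an ellipsoid. So let $1<p<2$.

Suppose that $\zeta$ is bounded and that $\beta=\ip\xi v+\zeta$ has a density bounded locally uniformly in $v$. Then $F(v)=\|\beta\|_p$ is twice continuously differentiable, and
\begin{equation}\label{eq:phess}
 \ip{\nabla^2F(v)e}e=(p-1)F^{1-p}\min_{b\in\R}\E\big(|\beta|^{p-2}(\ip\xi e-b\beta)^2\big).
\end{equation}
With $\zeta=0$ and $v\ne0$, this shows that Lemma~\ref{lem:profile} applies to $\Gamma_pK$. So we may assume that $K$ has an even profile $U$, pinched between $A$ and $B\le\Lambda A$.

Define $\zeta$ and $\sT U$ as in Section~\ref{sec:lift}, with the $L^p$-norm in place of $\ve_\nu$. The pair $(\xi,\beta)$ has density $(\pi V)^{-1}\Phi^{v,t}(x)_+^{-1/2}$. The density of $\beta$ is bounded by \eqref{eq:ui}, since $\{\Phi^{v,t}>0\}$ has diameter at most a constant times $(\max\Phi^{v,t})^{1/2}$. Using $\E\zeta=0$,
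\[
 \gamma(v):=F-\ip v{\nabla F}=F^{1-p}\,\E(|\beta|^{p-2}\beta\zeta)
 =\frac{(p-1)F^{1-p}}{\pi V}\iint|t|^{p-2}\,\Phi^{v,t}(x)_+^{1/2}\dint x\dint t .
\]
Normalise the integrand of the last integral to a probability density, and let $\mu_v$ be its $x$-marginal. We verify \eqref{eq:twosided}.

For the lower bound, allow $b$ in \eqref{eq:phess} to depend on $t$. Then apply Lemma~\ref{lem:var}(i) for each $t$ and use the convexity of matrix inversion.

For the upper bound, note that $|t|^{p-2}$ is a mixture of indicators of the intervals $[-s,s]$. Apply Lemma~\ref{lem:var}(ii) in $\R^{d+1}$ to $U(x)-y^2$ and the slabs $\{|\ip xv+y|\le s\}$, whose barycentres vanish by symmetry. This gives, for every $b$,
\[
 \frac{\ip{\nabla^2F(v)e}e}{\gamma(v)}\le b^2+\int\ip{H_U^{-1}(e-bv)}{e-bv}\dint\mu_v .
\]
Take $f=A_v^{-1}e$ and $b=\ip vf$, so that $e-bv=Af$. By \eqref{eq:resolvent} with $v=0$, the right-hand side is at most $\ip{A_vf}f-\Lambda^{-1}\ip{\bar\psi f}f$. The second inequality in \eqref{eq:resolvent} completes the proof of \eqref{eq:twosided}.

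The last step in the proof of Theorem~\ref{th:step} now shows that $\sT U$ is an even profile of $\Gamma_pK$ satisfying \eqref{eq:step}. Normalise so that $A=I$ and $r_U=1$, and note that $x_U=0$. The density of $\mu_v$ is proportional to
\[
 \int|\ip xv+y|^{p-2}(U(x)-y^2)_+^{1/2}\dint y .
\]
This function is at least $c(1+|v|)^{p-2}$ for $|x|\le1/(2\sqrt\Lambda)$. Its integral is at most $C(1+|v|)^{p-2}$, because $p>1$ and $\{y^2<U(x)\}$ lies in the unit ball. Hence all the measures $\mu_v$ dominate a fixed positive multiple of the uniform distribution on one ball. The proof of Theorem~\ref{th:exp} applies with $n_0=1$ and without translations.
\end{proof}

\subsection{Open problems}

Theorem~\ref{th:main} cannot hold for all law-determined sublinear expectations. If
\[
 \ve(\beta)=\lambda\operatorname{ess\,sup}\beta+(1-\lambda)\E\beta,\qquad\lambda\in(0,1],
\]
then the transform of every convex body is a homothetic copy of it. This expectation is not finite on $L^p$ for any $p<\infty$. We do not know whether the theorem extends to all law-determined sublinear expectations, other than the mean, which are finite on such a space. Our proof needs the same measure $\nu$ in all directions, so it does not cover suprema such as the expectiles.

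We also leave open the case of $\Gamma_p$ with $p>2$, where the weight $|t|^{p-2}$ is no longer a mixture of indicators of symmetric intervals. The local result of \cite{Reuter} holds in this range.

\end{document}
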